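\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Li}{Li}

\title{Pollard's rho has length $O(q/\log q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be an odd prime power and $c\in\F_q\setminus\{0,-2\}$. We prove that
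$x^2+c$ has $O(q/\log q)$ periodic points in $\F_q$ and that all its orbits
have length $O(q/\log q)$, with absolute constants. The first bound fails for
the two excluded parameters. The analogous bounds hold on a Zariski open set
of endomorphisms of $\Pb^k$ of degree $d$ whenever $d^k\geq5$. For all these
maps, the image of the $n$-th iterate has the size predicted by the random
map model when $n\to\infty$ and $n=o(\log q)$. Earlier results were confined
to $n=O(\log\log q)$. The proof describes the monodromy orbits of tuples of
leaves in the preimage tree and uses them in a sieve.

As an application, we improve Odoni's bound for the number of primes dividing
Sylvester's sequence.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results and applications}

\subsubsection{Main results}
Let $k\geq1$ and $d\geq2$, and put $D:=d^k$. Let $f$ be an endomorphism of
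$\Pb^k$ of algebraic degree $d$ defined over $\F_q$. We write $\Per(f)$ for
the set of its periodic points in $\Pb^k(\F_q)$, and $\rho(f)$ for the largest
cardinality of a forward orbit in $\Pb^k(\F_q)$. Both are controlled by the
numbers $I_n(f):=\#f^n(\Pb^k(\F_q))$, since
\begin{equation}\label{eq:image}
 \#\Per(f)\leq I_n(f),\qquad \rho(f)\leq n+I_n(f)\qquad(n\geq1).
\end{equation}

Pollard's factoring method \cite{Pol} iterates $x^2+c$ modulo a prime, with
$c\neq0,-2$, and its analysis treats this map as a random one. For a random
self-map of a set with $q$ elements, the orbits and the set of periodic points
have size of order $\sqrt q$, and the $n$-th image has about $2q/n$ elements
\cite{FO}. The best bound known to us for $x^2+c$ is Heath-Brown's
$O(q/\log\log q)$ \cite{HB}, which needs a hypothesis on the critical orbit or
on the starting point. This leaves two problems: to determine the parameters
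for which a uniform bound holds, and to get past $\log\log q$.
Our first theorem solves both.

\begin{mainthm}\label{thm:A}
There is an absolute constant $C$ such that, for every odd prime power $q$ and
every $c\in\F_q\setminus\{0,-2\}$, the map $f(x)=x^2+c$ satisfies
\[
 \#\Per(f)\leq\frac{Cq}{\log q},\qquad \rho(f)\leq\frac{Cq}{\log q}.
\]
\end{mainthm}

Every quadratic polynomial over $\F_q$ is conjugate to some $x^2+c$, and
Pollard's two exclusions are necessary for the first bound. If
$q\equiv3\pmod4$, then $x^2$ permutes the squares. The map $x^2-2$ has the
periodic point $z+z^{-1}\in\F_q$ for every $z$ of odd order dividing $q-1$ or
$q+1$, hence at least $(q-1)/4$ periodic points.

Let $\End_d^k$ be the $\Z$-scheme of endomorphisms of $\Pb^k$ of degree $d$.

\begin{mainthm}\label{thm:B}
Suppose that $d^k\geq5$. There are a dense open subscheme
$U_{d,k}\subset\End_d^k$ and a constant $C=C(d,k)$ such that, for every $q$
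and every $f\in U_{d,k}(\F_q)$,
\[
 \#\Per(f)\leq\frac{Cq^k}{\log q},\qquad \rho(f)\leq\frac{Cq^k}{\log q}.
\]
\end{mainthm}

In particular, if $f\in U_{d,k}$ is defined over a number field, these bounds
hold for all but finitely many reductions of $f$. The conditions that we
impose are explicit (Definition~\ref{def:weak}). They allow $f$ to be
postcritically finite, as every self-map of $\Pb^1$ over $\F_q$ is.

Both theorems follow from \eqref{eq:image} and the next result.

\begin{mainthm}\label{thm:C}
Let $f$ be as in Theorem~\ref{thm:A} or Theorem~\ref{thm:B}.
\begin{enumerate}
\item There is $\gamma=\gamma(d,k)>0$ such that $I_n(f)\asymp q^k/n$ for
$1\leq n\leq\gamma\log q$.
\item Fix $t\geq0$, and let $n\to\infty$ with $n=o(\log q)$. Uniformly in $f$,
the number of points of $\Pb^k(\F_q)$ with more than $tn$ rational preimages
under $f^n$ is
\[
 \bigl(2e^{-2t}+o(1)\bigr)\frac{q^k}{n}.
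\]
In particular, $I_n(f)\sim2q^k/n$.
\end{enumerate}
\end{mainthm}

\begin{rem}
We do not prove the conjectural bound $\rho(f)\leq q^{k/2+o(1)}$, or any power
saving. By Theorem~\ref{thm:C}(1), our bounds are the best that
\eqref{eq:image} can give with $n=O(\log q)$. The cases $d^k=3,4$ and
quadratic rational maps other than polynomials are not treated.
\end{rem}

\subsubsection{Applications}
The sieve also applies when the point is fixed and the prime varies.
Sylvester's sequence is defined by $w_1=2$ and $w_{j+1}=w_j^2-w_j+1$. Odoni
\cite{Od2} showed that $O(x/(\log x\,\log\log\log x))$ primes up to $x$ divide
one of its terms.

\begin{mainthm}\label{thm:D}
The number of primes $p\leq x$ dividing some $w_j$ is
\[
 O\Bigl(\frac{x}{\log x\,\log\log x}\Bigr).
\]
Under the Riemann hypothesis for Dedekind zeta functions it is
$O(x/\log^2x)$, and the sum of the reciprocals of these primes then converges.
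\end{mainthm}

\subsection{Further context and related work}
Bach \cite{Ba} studied the probability of an early collision in Pollard's
method. The use of Galois groups of iterates to count images goes back to
Odoni \cite{Od1}. Juul--Kurlberg--Madhu--Tucker \cite{JKMT} found, for each
$\varepsilon>0$, a Zariski open set of rational maps of $\Pb^1$ for which the
proportion of periodic points modulo large primes is at most $\varepsilon$.
For $d\geq5$, Theorem~\ref{thm:B} removes the dependence of this set on
$\varepsilon$ and gives a rate.

Heath-Brown \cite{HB} proved that
$I_n(f)=\mu_nq+O(2^{4^n}\sqrt q)$, with $\mu_n\sim2/n$, for a quadratic
polynomial whose critical orbit has no repetition up to time $n$. He deduced
the bound $O(q/\log\log q)$ for the orbit of the critical point, and for all
orbits of $x^2+1$ modulo a prime. His proof computes all moments of the number
of preimages from the curves $f^n(x_1)=\dots=f^n(x_a)$. Related estimates, also
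on the scale $\log\log q$, are due to Shao \cite{Sh}, Juul \cite{Ju} and Garton
\cite{Ga}. For qualitative results on a fixed postcritically finite map, see
Bridy--Jones--Kelsey--Lodge \cite{BJKL} and Fari\~na-Asategui--Radi \cite{FR}.
The latter use a freedom of sections similar to our
Lemma~\ref{lem:K-properties}(2).

The idea behind this paper comes from Zhang's work on centralizers \cite{Zh}.
He shows that, for a simple endomorphism of $\Pb^k$, the monodromy orbit of two
leaves of the preimage tree depends only on the time at which they first
coalesce \cite[Lemma~3.13]{Zh}. His proof produces elements that act below one
vertex and not below another, and then takes normal closures. We extend this
from pairs to tuples, and to postcritically finite maps over finite fields.
For quadratic polynomials we use Pink's generators \cite{Pi} and the standard
commutator technique for branch groups. Alternating kernels like those of
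Lemma~\ref{lem:alt} were obtained for compositions of polynomials by
K\"onig--Neftin--Rosenberg \cite{KNR}. The marked leaf in our sieve is the
spine of Lyons--Pemantle--Peres \cite{LPP}, and the limit laws are those of
Kolmogorov and Yaglom for critical branching processes.

\subsection{Outline of the proof of Theorem~\ref{thm:C}}
The Galois closure of $f^n$ has degree doubly exponential in $n$. This is the
source of the restriction $n=O(\log\log q)$. We never count points on it.
Instead, for a small rooted tree $\tau$, we count configurations of preimages
arranged according to $\tau$. They form a variety of degree $e^{O(|\tau|)}$,
so we can allow $|\tau|$ to be of order $\log q$. The components of this
variety are the monodromy orbits on copies of $\tau$. We show that their
number does not change when a branch is added far from the other branchings.

For $x\in\Pb^k(\F_q)$, let $X(x)$ be the number of rational points with the
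same image as $x$ under $f^n$. Let $Z_j(x)$ count those that first coalesce
with $x$ at time $j$. Then
\[
 I_n(f)=\sum_x\frac1{X(x)},\qquad X=1+Z_1+\dots+Z_n.
\]
We must show that $X$ is rarely much smaller than $n$. We group the $Z_j$ into
blocks of geometrically increasing length, and majorize the event that a block
is small by the square of a polynomial of fixed degree. The product of these
majorants involves only trees with $O(n)$ vertices. It shows that $X\leq u$
for a proportion $O((u/n)^{3/2})$ of the points, which is enough.

\subsection*{Organization}
Section~\ref{sec:weak} constructs $U_{d,k}$. Section~\ref{sec:mono} studies the
monodromy orbits of subtrees, and Section~\ref{sec:sieve} develops the sieve.
Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} are proved in
Section~\ref{sec:count}, and Theorem~\ref{thm:D} in Section~\ref{sec:sylvester}.

\subsection*{Convention}
Implied constants depend at most on $d$, $k$ and the indicated subscripts.
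We write $[g,h]:=g^{-1}h^{-1}gh$.

\section{Weakly simple endomorphisms}\label{sec:weak}

Let $R_f$ be the ramification locus of $f$ and $B_f:=f(R_f)$ its branch locus.
The following conditions are understood over an algebraic closure of the base
field. For $k=1$, an irreducible hypersurface is a point.

\begin{defi}\label{def:weak}
An endomorphism $f$ is \emph{weakly simple} if:
\begin{enumerate}
\item[(W1)] $f$ is separable, and a general point of each component of $B_f$
has exactly $D-1$ preimages;
\item[(W2)] no irreducible hypersurface $E$ satisfies
$f^{-1}(E)\subset R_f\cup B_f$.
\end{enumerate}
\end{defi}

\begin{prop}\label{prop:open}
If $D\geq5$, there is a dense open subscheme $U_{d,k}\subset\End_d^k$ all of
whose points are weakly simple.
\end{prop}

\begin{proof}
A hypersurface violating (W2) is the image of a component of $R_f\cup B_f$.
So both conditions concern hypersurfaces of bounded degree, and they define a
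constructible subset of the irreducible scheme $\End_d^k$. It suffices to
check them for a general complex $f$.

Let $k=1$. A general $f$ has $2d-2$ distinct critical values, which gives (W1).
After composing $f$ on the left with a general M\"obius map, its critical
values have distinct images. A fiber then has at least $d-1\geq4$ points, of
which at most one lies in $R_f$ and at most one in $B_f$. This gives (W2).

Let $k\geq2$. By \cite[Definition~2.1 and Proposition~2.9]{Zh}, a general $f$
is simple: its ramification divisor is integral, $R_f\to B_f$ is birational,
$B_f\subsetneq f^{-1}(f(B_f))$, and $f$ is not postcritically finite. The first
two properties give (W1). Suppose that $f^{-1}(E)\subset R_f\cup B_f$. By the
third property, $f^{-1}(E)\neq B_f$. Hence $R_f\subset f^{-1}(E)$ and $E=B_f$.
As $D>2$, the set $f^{-1}(B_f)$ has a second component, which must be $B_f$.
Then $f(B_f)=B_f$, contrary to the fourth property.
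\end{proof}

\section{Monodromy orbits of subtrees}\label{sec:mono}

\subsection{Trees and weights}
All trees are rooted, and $|\tau|$ is the number of vertices of $\tau$. An
\emph{embedding} of trees is an injection preserving the root and the parent
relation. An \emph{$n$-tree} is a finite tree whose leaves all have depth $n$.
The \emph{height} of one of its vertices is $n$ minus the depth.

A \emph{branch vertex} is a vertex with at least two children. An \emph{arm} is
a descending path from a branch vertex $p$ to a leaf that contains no other
branch vertex. To \emph{delete} it is to remove its vertices other than $p$.
The arm is \emph{isolated} if $p$ has exactly two children and lies at distance
at least $4$ from every other branch vertex.

\begin{defi}\label{def:weight}
A \emph{weight} is a function $\kappa$ on isomorphism classes of $n$-trees such
that:
\begin{enumerate}
\item[(K1)] $\kappa=1$ on the path, and $0\leq\kappa(\tau)\leq8^b$ if $\tau$ has
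$b+1$ leaves;
\item[(K2)] $\kappa$ is unchanged by the deletion of an isolated arm.
\end{enumerate}
\end{defi}

Let $f$ be a separable endomorphism over $\F_q$ and $y$ the generic point of
$\Pb^k$. The \emph{preimage tree} $T$ has the geometric points of $f^{-j}(y)$
as vertices of depth $j$, the parent of $x$ being $f(x)$. The absolute Galois
groups of $\overline\F_q(y)$ and $\F_q(y)$ act on $T$, with images
$G\triangleleft G^{\mathrm{ar}}$. As $\Pb^k$ is irreducible, $G$ is transitive
at each depth. Each vertex $v$ is itself a generic point, so the stabilizer of
$v$ induces a copy of $G$ on the subtree below $v$.

For a finite tree $\tau$, let $\Emb(\tau)$ be the set of its embeddings in $T$.
Let $o(\tau)$ be the number of $G$-orbits on $\Emb(\tau)$, and $\kappa_f(\tau)$
the number of those that are stable under $G^{\mathrm{ar}}$. The goal of this
section is the following statement.

\begin{prop}\label{prop:orbits}
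Let $f$ be as in Theorem~\ref{thm:A}, or weakly simple with $D\geq5$. Let
$\tau'$ be obtained from an $n$-tree $\tau$ by deleting an arm. Then
$o(\tau)\leq8\,o(\tau')$, and $o(\tau)=o(\tau')$ if the arm is isolated.
Consequently, $\kappa_f$ is a weight.
\end{prop}

The last assertion follows from the others. Indeed, (K1) is obtained by
deleting arms until a path remains. For an isolated arm, restriction gives a
$G^{\mathrm{ar}}$-equivariant surjection $\Emb(\tau)/G\to\Emb(\tau')/G$ between
sets of the same size, whence (K2).

\subsection{Weakly simple endomorphisms}
Here $f$ is weakly simple and $D\geq5$. Let $G(n)$ be the subgroup fixing all
vertices of depth $n$, and $\Alt(v)$ the alternating group on the children
of $v$.

\begin{lem}\label{lem:alt}
For every $n\geq0$, the group induced by $G(n)$ at depth $n+1$ contains the
product of the groups $\Alt(v)$ over all $v$ of depth $n$.
\end{lem}

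\begin{proof}
By purity and the simple connectedness of $\Pb^k$, the action of $G$ at depth
one is generated by inertia groups along components of $B_f$. By (W1), each of
them acts through a transposition. The action is transitive, so it is that of
$S_D$. This proves the case $n=0$, and shows that the stabilizer of any vertex
induces $S_D$ on its children.

Let $n\geq1$ and assume the lemma at smaller depths. Let $M$ be the commutator
subgroup of the group induced by $G(n)$ at depth $n+1$. It lies in
$\prod_v\Alt(v)$ and is normalized by $G$.

\emph{Step 1: $M$ surjects onto each factor.}
If $G(n)=G(n+1)$, the same equality on the subtrees at depth one gives
$G(n+1)=G(n+2)$, and so on. Then $G$ is finite, contrary to its transitivity
at every depth. So $G(n)$ acts nontrivially on the children of some, hence of
every, vertex $v$ of depth $n$. It induces there a normal subgroup of $S_D$,
whose commutator subgroup is $\Alt(v)$.

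\emph{Step 2: for $v\neq v'$ of depth $n$, some element of $G$ fixes $v$ and
$v'$, transposes two children of $v$, and fixes all children of $v'$.}
By the induction hypothesis, the orbit of $(v,v')$ depends only on the least
$j$ with $f^j(v)=f^j(v')$. It therefore suffices to fix $v$ and to treat one
$v'$ for each $1\leq j\leq n$.

Let $\mathcal O$ be the strict henselization of the valuation ring of
$\overline\F_q(v)$ along a component of $B_f$. Let $b$ be the reduction of
$v\in\Pb^k(\mathcal O)$. Every point in the grand orbit of $b$ is a generic
point of an irreducible hypersurface. By (W1) it has at least $D-2$ unramified
preimages, and by (W2) it has one outside $R_f\cup B_f$. Choosing successive
preimages of $f^j(b)$, we obtain $b'\notin B_f$ such that $f^j$ is \'etale at
$b'$ and
\[
 f^j(b')=f^j(b),\qquad f^{j-1}(b')\neq f^{j-1}(b).
\]
By Hensel's lemma, $b'$ lifts to $v'\in\Pb^k(\mathcal O)$ with
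$f^j(v')=f^j(v)$, and all children of $v'$ lie in $\Pb^k(\mathcal O)$. The
absolute Galois group of the fraction field of $\mathcal O$ fixes $v$, $v'$ and
these children. By (W1), it induces a transposition on the children of $v$.

\emph{Step 3: conclusion.}
Take commutators of $M$ with the element of Step~2. This shows that the image
of $M$ in $\Alt(v)\times\Alt(v')$ contains a nontrivial element $(a,1)$. By
Step~1 and simplicity, the image is the whole product. A subgroup of a product
of finite nonabelian simple groups that surjects onto every pair of factors is
the full product \cite[Lemma~3.3]{Ri}.
\end{proof}

\begin{lem}\label{lem:three}
Let $\theta\subset T$ be a finite subtree containing the root, and let
$v\in\theta$. Every $3$-cycle on children of $v$ outside $\theta$ is induced by
an element of $G$ that fixes $\theta$ pointwise.
\end{lem}

\begin{proof}
Let $j_0$ be the depth of the children of $v$. By Lemma~\ref{lem:alt}, some
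$g\in G$ induces the $3$-cycle and fixes $\theta$ up to depth $j_0$. Suppose
that $g$ induces it and fixes $\theta$ up to depth $j\geq j_0$. Then so does
$g^4$, which permutes evenly the children of each vertex of $\theta$ of depth
$j$. By Lemma~\ref{lem:alt}, we can multiply $g^4$ by an element of $G(j)$ so
that it fixes all these children. Induction on $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbits} for weakly simple $f$]
Extend an embedding of $\tau'$ along the arm, one vertex at a time. When at
least three children are available, Lemma~\ref{lem:three} shows that all
choices are equivalent under the stabilizer of the vertices already placed.
This can fail only at the first step, and then there are at most two choices.
For an isolated arm, $D-1\geq4$ children are available at the first step.
\end{proof}

\subsection{Quadratic polynomials}
Now let $f(x)=x^2+c$, with $q$ odd. Let $r$ be the cardinality of
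$\{f^i(0)\mid i\geq1\}$, and define $0\leq s<r$ by $f^{r+1}(0)=f^{s+1}(0)$. Put
$\ell:=r-s$. The cases $(s,r)=(0,1)$ and $(1,2)$ correspond to $c=0$ and
$c=-2$. We exclude them, so
\[
 \ell\geq2,\qquad\text{or}\qquad \ell=1\text{ and }s\geq2.
\]

On the tree of binary words, let $\sigma$ change the first letter. Let
$(h_0,h_1)$ be the automorphism that fixes the first letter $i$ and acts by
$h_i$ on the rest of the word. We call $h_0$ and $h_1$ its \emph{sections}.

\begin{thm}[Pink {\cite[\S\S1.7, 2.4, 3.4]{Pi}}]\label{thm:pink}
One can identify $T$ with the tree of binary words so that $G$ is the closure
of the group generated by $g_1,\dots,g_r$, where $g_{i+1}=(g_i,1)$ for
$i\notin\{s,r\}$, and
\[
 g_1=(g_r,1)\sigma\quad\text{if }s=0,\qquad
 g_1=\sigma,\quad g_{s+1}=(g_s,g_r)\quad\text{if }s\geq1.
\]
\end{thm}

Orbits on $\Emb(\tau)$ are unaffected by passing to a dense subgroup. So in
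this subsection we let $G$ denote the abstract group generated by the $g_i$.
We call $g_i$ \emph{ordinary} if $i\notin\{s,r\}$. An element is \emph{active}
if it changes the first letter. If $s\geq1$, all the $g_i$ are involutions.

For $N\triangleleft G$, let $N^*$ be the group of sections of the inactive
elements of $N$. Each of the two coordinates gives the whole of $N^*$. The
recursion shows that $G^*=G$; for $s=0$, use $g_1^2=(g_r,g_r)$. It follows that
$N^*\triangleleft G$. Likewise, if $(h,1)\in N$, then $N\supset N'\times N'$,
where $N'$ is the normal closure of $h$. Finally, for normal subgroups
$A,A',B,B'$,
\begin{equation}\label{eq:comm}
 A\supset A'\times A'\ \text{ and }\ B^*\supset B'
 \quad\Longrightarrow\quad [A,B]\supset[A',B']\times[A',B'],
\end{equation}
since $[(a,1),(b,b')]=([a,b],1)$.

The element $g_2$ is inactive, and exactly one of its sections is active.
Consequently,
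\begin{equation}\label{eq:active}
 \text{if $x$ is active, both sections of $[x,g_2]$ are active.}
\end{equation}

\begin{lem}\label{lem:K}
There is $K\triangleleft G$ such that $K\times K\subset K$ and $K^*$ contains
an active element.
\end{lem}

\begin{proof}
Extend the indices by $g_{i+\ell}:=g_i$ for $i>s$, and let $N_i$ be the normal
closure of $g_i$. Then $N_{i+1}^*\supset N_i$ for all $i$, and
$N_{i+1}\supset N_i\times N_i$ if $g_i$ is ordinary.

If $\ell\geq2$, at least one of $g_i$ and $g_{i+1}$ is ordinary. By
\eqref{eq:comm}, the group $[N_{i+1},N_{i+2}]$ contains
$[N_i,N_{i+1}]\times[N_i,N_{i+1}]$. Let $K$ be generated by all the
$[N_i,N_{i+1}]$.

If $\ell=1$ and $s\geq3$, then $[g_1,g_3]=(g_2,g_2)$, so $N_1^*\supset N_2$.
Also $N_2\supset N_1\times N_1$. By \eqref{eq:comm}, we may take
$K:=[N_1,N_2]$. In both cases $[g_1,g_2]\in K$, and \eqref{eq:active} applies.

There remains the case $(s,r)=(2,3)$. The generators are $\mathsf a=\sigma$,
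$\mathsf b=(\mathsf a,1)$ and $\mathsf c=(\mathsf b,\mathsf c)$. They satisfy
$\mathsf{abab}=\mathsf{baba}=(\mathsf a,\mathsf a)$. Let $K$ be the normal
closure of
\[
 z:=[\mathsf a,\mathsf{bc}]=\mathsf{acbabc}=(\mathsf{cab},\mathsf{bac}).
\]
Both sections of $z$ are active, and $[z,\mathsf b]=(\mathsf{bacacaba},1)$.
The word $\mathsf{bacacaba}$ is conjugate to
$\mathsf{abab\,acac}=\mathsf{bab\,cac}$, and so is $z$. Hence
$K\times K\subset K$.
\end{proof}

For every vertex $u$, the group $G$ therefore contains the copy of $K$ that
acts below $u$ and fixes everything else. A \emph{fork} is a tree with two
leaves whose branch vertex is the root.

\begin{lem}\label{lem:K-properties}
\begin{enumerate}
\item $o(\tau)=1$ for every fork $\tau$.
\item For every vertex $w$ of depth $3$ and every $g\in G$, some element of $K$
fixes $w$ and acts as $g$ below $w$.
\end{enumerate}
\end{lem}

\begin{proof}
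(1) By \eqref{eq:active}, if $N\triangleleft G$ contains an active element, so
does $N^*$. By induction, such an $N$ is transitive at every depth. This
applies to $K^*$. The elements $g_1$, $g_2$ and $g_1^{-1}g_2g_1$ generate all
automorphisms of the first two levels, so two embeddings of a fork can be made
to agree up to depth $2$. The group $K\times K$ then moves the rest of the two
arms independently and transitively.

(2) We must show that $K^{***}=G$. From $K\subset K^*$ we get
$K^{**}\subset K^{***}$. Take an active element $x=(x_0,x_1)\sigma$ of $K^*$.
For $h=(h_0,h_1)\in G$, the first section of $[x,h]$ is
$x_1^{-1}h_1^{-1}x_1h_0$. Thus $h_0$ and $h_1$ are conjugate modulo $K^{**}$.
In particular, all ordinary generators lie in $K^{**}$.

If $\ell\geq2$, then $g_{s+1}$ is ordinary. The remaining generators are
sections of $g_{s+1}$, or of $g_1^2$ when $s=0$. So they lie in $K^{***}$.

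If $\ell=1$, take $h=g_r=(g_s,g_r)$. We obtain $g_rg'\in K^{**}$ for some
conjugate $g'$ of $g_s$. Since $s\geq2$, the element $g'$ is inactive and has a
trivial section. Hence $g_s$ or $g_r$ is a section of $g_rg'$, and lies in
$K^{***}$. They are conjugate modulo $K^{***}$, so both do.
\end{proof}

For a vertex $w$ of a finite tree $\tau$, let $\tau_w$ be the subtree rooted at
$w$. Let $\tau^w$ be the tree obtained by removing the strict descendants
of $w$.

\begin{lem}\label{lem:cut}
Suppose that $w$ has depth at least $3$ and that none of its three nearest
ancestors is a branch vertex. Then $o(\tau)=o(\tau^w)\,o(\tau_w)$.
\end{lem}

\begin{proof}
Identifying the subtree of $T$ below any vertex with $T$ gives a surjection
\[
 \Emb(\tau)/G\longrightarrow\Emb(\tau^w)/G\times\Emb(\tau_w)/G.
\]
Suppose that two embeddings agree on $\tau^w$ and differ by $g\in G$ on
$\tau_w$. Let $u$ be the third ancestor of $w$. By
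Lemma~\ref{lem:K-properties}(2), the copy of $K$ below the image of $u$ contains
an element that fixes the image of $w$ and acts below it as $g$. This element
fixes the image of $\tau^w$, because the part of $\tau^w$ below $u$ is the path
to $w$. So the map is injective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbits} for quadratic $f$]
Let $p$ be the branch vertex of the arm. Let $w$ be the vertex of the arm at
distance $4$ from $p$, or its leaf if the arm is shorter. By
Lemma~\ref{lem:cut}, $o(\tau)=o(\tau^w)$. An embedding of $\tau'$ has at most
$2^3$ extensions to $\tau^w$, so $o(\tau)\leq8\,o(\tau')$.

Suppose that the arm is isolated. Attaching a path above the root does not
change $o$, so we may apply Lemma~\ref{lem:cut} at $p$ in both $\tau$ and
$\tau'$. This reduces us to the case where $p$ is the root. If $\tau'$ is a
path, then $\tau$ is a fork and $o(\tau)=1=o(\tau')$. Otherwise $\tau'$ has a
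unique vertex $w'$ of depth $4$. Lemma~\ref{lem:cut} at $w'$ and
Lemma~\ref{lem:K-properties}(1) give $o(\tau)=o(\tau_{w'})=o(\tau')$.
\end{proof}

\section{A sieve on trees}\label{sec:sieve}

Let $n\geq2$, and let $\T$ be a random finite tree of depth at most $n$, taking
finitely many values. Let $X$ be the number of its vertices of depth $n$, and
$e(\tau)$ the expected number of embeddings of $\tau$ in $\T$. We say that $\T$
is \emph{$A$-regular} if there is a weight $\kappa$ such that
\[
 |e(\tau)-\kappa(\tau)|\leq n^{-A}
 \qquad\text{for every $n$-tree $\tau$ with }|\tau|\leq An.
\]

\begin{prop}\label{prop:sieve}
There is an absolute constant $A_0$ with the following properties.
\begin{enumerate}
\item If $\T$ is $A_0$-regular, then $\Prob(X>0)\asymp1/n$, with absolute
implied constants.
\item Consider a sequence of such trees with $n\to\infty$ that is eventually
$A$-regular for every $A$. Then $n\Prob(X>tn)\to2e^{-2t}$ for all $t\geq0$.
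\end{enumerate}
\end{prop}

\subsection{Shapes}
We define a measure $\nu$ on trees with a marked vertex $x$ of depth $n$ by
\[
 \nu(\Phi):=\Ex\sum_x\Phi(\T,x).
\]
Thus $\Prob(X>0)=\nu(1/X)$. The total mass of $\nu$ is the value of $e$ on the
path. It lies in $[1/2,2]$ if $\T$ is $A$-regular with $A\geq2$. The
\emph{spine} is the path from the root to $x$. Let $Z_j$ be the number of
vertices of depth $n$ whose ancestral line joins the spine at height $j$. For
an interval $J\subset[1,n]$, put $W_J:=\sum_{j\in J}Z_j$. Then
$X=1+W_{[1,n]}$.

A \emph{$(J,a)$-shape} is an isomorphism class of $n$-trees with a list
$(x,x_1,\dots,x_a)$ of all their leaves, such that each $x_i$ joins the spine
at a height in $J$. Repetitions among the $x_i$ are allowed. Shapes for
pairwise disjoint intervals $J_i$ can be glued along the spine. Sorting tuples
of vertices by the tree that they span gives
\begin{equation}\label{eq:expand}
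 \nu\Bigl(\prod_iW_{J_i}^{a_i}\Bigr)=\sum_{(\tau_i)}e(\tau),
\end{equation}
where $\tau_i$ runs over the $(J_i,a_i)$-shapes and $\tau$ is the glued tree.

A $(J,a)$-shape is \emph{sparse} if it has exactly $a$ branch vertices and
their heights differ pairwise by at least $4$. Each branch vertex then has two
children. The unique shape with $a=0$ is sparse.

For $0\leq\epsilon<1$, let $Y_\epsilon$ be the sum of two independent random
variables, each equal to $0$ with probability $\epsilon$ and otherwise
exponential of mean $1/2$.

\begin{lem}\label{lem:shapes}
Fix $a\geq1$ and $\epsilon$, and let $J=(\epsilon h,h]$ with $h\leq n$. As
$h\to\infty$, there are $(\Ex Y_\epsilon^a+o(1))h^a$ sparse $(J,a)$-shapes and
$O_a(h^{a-1})$ others.
\end{lem}

\begin{proof}
A shape is determined by one of finitely many combinatorial types and by the
heights of its branch vertices, of which there are at most $a$. This gives the
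second bound. It remains to count the shapes in which every vertex has at most
two children.

Consider the branching process with $0$ or $2$ children, each with probability
$1/2$. Every finite tree with at most two children per vertex has on average
exactly one embedding in it. Let $\zeta_j$ be independent variables, with
$\zeta_j$ distributed as the size of generation $j-1$. The number that we seek
is then $\Ex(\sum_{j\in J}\zeta_j)^a$. Counting trees with $a$ labelled leaves
in the same way gives
\[
 \Ex\zeta_j^a=\binom{j-1}{a-1}\prod_{i=2}^a\binom i2+O_a(j^{a-2})
 =a!\,(j/2)^{a-1}+O_a(j^{a-2}).
\]
The $a$-th cumulant of $\zeta_j$ has the same expansion. So the $a$-th cumulant
of $h^{-1}\sum_{j\in J}\zeta_j$ tends to
$(a-1)!\,2^{1-a}(1-\epsilon^a)$. These limits are the cumulants of
$Y_\epsilon$, whose Laplace transform is
$\bigl((2+\epsilon\lambda)/(2+\lambda)\bigr)^2$.
\end{proof}

\subsection{The lower tail}

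\begin{lem}\label{lem:tail}
If $\T$ is $A_0$-regular and $A_0$ is large enough, then
\[
 \nu(X\leq u)\ll(u/n)^{3/2}\qquad(u\geq1).
\]
\end{lem}

\begin{proof}
Put $H:=2^{10}$ and $\epsilon:=2/H$. The law of $Y_\epsilon$ has an exponential
moment, so polynomials are dense in its $L^2$ space. It has an atom of mass
$\epsilon^2$ at $0$. Approximate the indicator of this atom by a real
polynomial $P$, and put $Q:=2P^2$. In this way we fix $Q\geq0$ and $\eta>0$
such that
\[
 Q\geq1\text{ on }[0,\eta],\qquad
 \Ex Q(Y_\epsilon)<3\epsilon^2<H^{-3/2}.
\]
Write $Q(y)=\sum_{a\leq m}Q_ay^a$ and $J_i:=(2H^{i-1},H^i]$. Give a
$(J_i,a)$-shape the coefficient $Q_aH^{-ia}$. Let $S_i$ be the sum of the
coefficients of the sparse shapes, over all $a\leq m$. Let $S_i'$ be the sum of
the absolute values of the coefficients of the other shapes. By
Lemma~\ref{lem:shapes}, $S_i\to\Ex Q(Y_\epsilon)$ and $S_i'\to0$. So there is an
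absolute constant $i_0\geq2$ with
\begin{equation}\label{eq:block}
 |S_i|+8^mS_i'\leq H^{-3/2}\qquad(i\geq i_0).
\end{equation}
The sum of the absolute values of all the coefficients for $J_i$ is at most an
absolute constant $B\geq1$.

Let $\mathcal I$ be the set of $i\geq i_0$ with $u/\eta\leq H^i\leq n$. If
$X\leq u$, then $W_{J_i}\leq\eta H^i$ for all $i\in\mathcal I$. Hence
\[
 \nu(X\leq u)\leq\nu\Bigl(\prod_{i\in\mathcal I}Q(W_{J_i}/H^i)\Bigr).
\]
Expand the right side by \eqref{eq:expand}. The trees that occur have at most
$n+1+2mn$ vertices. For large $A_0$, replacing $e$ by $\kappa$ therefore costs
at most
\[
 n^{-A_0}B^{\log n/\log H}\leq n^{-2}.
\]

Consider a glued tree in which $\tau_i$ is sparse. The intervals are separated
by gaps longer than $4$. So the lowest branch vertex of $\tau_i$ carries an
isolated arm that is not part of the spine. Deleting such arms one after
another and using (K2), we may remove $\tau_i$ without changing $\kappa$. Once
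all the sparse shapes are removed, (K1) bounds $\kappa$ by a factor $8^m$ for
each remaining shape. Now fix the indices at which the shape is not sparse,
together with these shapes, and sum first over the sparse ones. By
\eqref{eq:block}, the expansion with $\kappa$ in place of $e$ has absolute
value at most
\[
 \prod_{i\in\mathcal I}\bigl(|S_i|+8^mS_i'\bigr)
 \leq H^{-3\#\mathcal I/2}\ll(u/n)^{3/2}.
\]
Since $n^{-2}\leq(u/n)^{3/2}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
Summing Lemma~\ref{lem:tail} over dyadic values of $u$ gives
\begin{equation}\label{eq:ui}
 \nu\Bigl(\frac nX\,\mathbf 1_{X\leq\delta n}\Bigr)\ll\delta^{1/2}
 \qquad(0<\delta\leq1).
\end{equation}
With $\delta=1$, we obtain $\nu(1/X)\ll1/n$. By \eqref{eq:expand} and (K1), we
also have $\nu(X)\ll n$. The Cauchy--Schwarz inequality gives
$\nu(1/X)\geq\nu(1)^2/\nu(X)\gg1/n$. This proves (1).

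For (2), apply \eqref{eq:expand} with the single interval $[1,n]$. Sparse
shapes have weight $1$ by (K2), and the others have weight at most $8^a$. By
Lemma~\ref{lem:shapes}, all moments of $X/n$ under $\nu$ converge to those of
$Y_0$. The law of $Y_0$ has density $4ye^{-2y}$ and is determined by its
moments, so $X/n$ converges to it in distribution. Together with
\eqref{eq:ui}, this yields
\[
 n\Prob(X>tn)=\nu\Bigl(\frac nX\,\mathbf 1_{X>tn}\Bigr)
 \longrightarrow\int_t^\infty4e^{-2y}\,dy=2e^{-2t}.\qedhere
\]
\end{proof}

\section{Point counts and proof of Theorems~\ref{thm:A}, \ref{thm:B}
and~\ref{thm:C}}\label{sec:count}

We use two estimates from \cite[Lemma~2.1 and Theorem~7.1]{CM}. An affine
$\F_q$-variety $V$ of dimension $m$ and degree $\delta$ has at most
$\delta q^m$ rational points. If it is absolutely irreducible, $m>0$ and
$q>2(m+1)\delta^2$, then
\begin{equation}\label{eq:CM}
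 |\#V(\F_q)-q^m|\leq(\delta-1)(\delta-2)q^{m-1/2}+5\delta^{13/3}q^{m-1}.
\end{equation}
The dimension of the ambient space does not appear in these bounds.

Let $f$ be separable, and choose $y\in\Pb^k(\F_q)$ uniformly at random. Let $\T$
be the tree whose vertices of depth $j\leq n$ are the rational points of
$f^{-j}(y)$.

\begin{lem}\label{lem:count}
There is $C_0=C_0(d,k)$ such that every $n$-tree $\tau$ satisfies
\[
 |e(\tau)-\kappa_f(\tau)|\leq C_0^{|\tau|}q^{-1/2}.
\]
\end{lem}

\begin{proof}
Embeddings of $\tau$, with variable root, are tuples $(x_v)_{v\in\tau}$ in which
$f(x_v)$ is the coordinate at the parent of $v$ and siblings have distinct
coordinates. There are at most $D^{|\tau|}$ of them over each root. The lemma
is therefore trivial unless $q$ exceeds a large constant to the power $|\tau|$,
which we now assume.

Let $L$ be the hyperplane at infinity. Let $\Delta$ be the union of the branch
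locus of $f^n$ and of $L,f(L),\dots,f^n(L)$. It is a hypersurface of degree
$e^{O(n)}$. As $n<|\tau|$, the roots in $\Delta$ account for
$e^{O(|\tau|)}q^{k-1}$ rational tuples.

Over $\Pb^k\setminus\Delta$, the embeddings form a finite \'etale cover $V$ with
generic fiber $\Emb(\tau)$. Its geometric components are disjoint and
correspond to the $G$-orbits. Exactly $\kappa_f(\tau)$ of them are defined over
$\F_q$, and the others have no rational points.

The variety $V\subset\mathbb A^{k|\tau|}$ is open in the zero set of at most
$k|\tau|$ polynomials of degree at most $d+1$. By B\'ezout's inequality, the
closures of its components have total degree at most $(d+1)^{k|\tau|}$. These
closures have at most $D^{|\tau|}$ points over each point of $\Delta$. Applying
\eqref{eq:CM} to those defined over $\F_q$ gives
\[
 \#V(\F_q)=\kappa_f(\tau)q^k+O\bigl(e^{O(|\tau|)}q^{k-1/2}\bigr).
\]
It remains to divide by $\#\Pb^k(\F_q)$.
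\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $U_{d,k}$ from Proposition~\ref{prop:open}. By
Proposition~\ref{prop:orbits}, $\kappa_f$ is a weight. By
Lemma~\ref{lem:count}, $\T$ is $A$-regular as soon as
$C_0^{An}n^A\leq q^{1/2}$. For $A=A_0$ this holds when $n\leq\gamma\log q$, with
$\gamma$ small. If $n=o(\log q)$, it holds eventually for every $A$. Here $X$ is
the number of rational preimages of $y$ under $f^n$, so
Proposition~\ref{prop:sieve} gives both assertions. The case $n=1$ of (1) is
trivial.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Apply \eqref{eq:image} and Theorem~\ref{thm:C}(1) with
$n=\lfloor\gamma\log q\rfloor$. The bounded values of $q$ for which $n=0$ are
absorbed by the constant.
\end{proof}

\section{Sylvester's sequence and proof of Theorem~\ref{thm:D}}
\label{sec:sylvester}

Put $f(z):=z^2-z+1$. Odoni \cite{Od2} proved that the Galois group of $f^n$
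over $\Q$ is the full automorphism group of the binary tree of depth $n$.

We also need the prime ideal theorem in the form of
\cite[Theorems~1.1, 1.3 and~1.4]{LO}, the last of which is due to Stark. Let $L$
be a tower of quadratic extensions of $\Q$, of degree $N>1$ and absolute
discriminant $\Delta_L$. Let $\pi_L(x)$ count its prime ideals of norm at most
$x$. If $\log x\geq10N(\log\Delta_L)^2$, then
\begin{equation}\label{eq:PIT}
 \pi_L(x)-\Li(x)\ll x^\beta+x\exp\bigl(-c_1\sqrt{(\log x)/N}\bigr),
\end{equation}
where $1-\beta\gg\min\{1/\log\Delta_L,\Delta_L^{-1/N}\}$ and $c_1>0$ is
absolute. Under the Riemann hypothesis for $L$, the left side is
$O(x^{1/2}\log(\Delta_Lx^N))$ for all $x\geq2$.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Choose a prime $p\leq x$ uniformly at random. Let $\T$ be the tree of preimages
of $0$ in $\F_p$, up to depth $n$. If $p\mid w_j$ with $j>n$, then $X>0$. At
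most $2^n$ primes divide $w_1\cdots w_n$. So the number of primes to be counted
is at most $\pi(x)\Prob(X>0)+2^n$.

Put $\kappa(\tau):=1$ if every vertex of $\tau$ has at most two children, and
$\kappa(\tau):=0$ otherwise. This is a weight, and $e(\tau)=0$ in the second
case. In the first case, start from $z=0$ at the root. At each vertex $v$ that
is not a leaf, adjoin a root of $f(Z)-z_v$; this determines the values at the
children of $v$. By Odoni's theorem, the resulting ring is an order
$\mathcal O_\tau$ in a tower $L$ of quadratic extensions, of degree
$N\leq2^{|\tau|}$.

All complex preimages of $0$ have modulus less than $3$. Hence the conjugates
of the relative discriminants $4z_v-3$ have modulus at most $15$, and
$|\operatorname{disc}\mathcal O_\tau|^{1/N}\leq4^{|\tau|}$. For $p$ not dividing
this discriminant, the embeddings of $\tau$ in $\T$ correspond to the primes of
$L$ of norm $p$. Therefore
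\[
 \pi(x)\,e(\tau)=\pi_L(x)+O\bigl(N\sqrt x+N^2|\tau|\bigr).
\]

Take $n=\lfloor\gamma\log\log x\rfloor$ and $|\tau|\leq A_0n$, with $\gamma$ so
small that $4^{A_0n}\leq(\log x)^{1/10}$. Then \eqref{eq:PIT} gives
\[
 e(\tau)=1+O\bigl(\exp(-(\log x)^{1/3})\bigr).
\]
So $\T$ is $A_0$-regular for large $x$, and Proposition~\ref{prop:sieve} gives
$\Prob(X>0)\ll1/\log\log x$.

Under the Riemann hypothesis, take $n=\lfloor\gamma\log x\rfloor$ with $\gamma$
small. Then $e(\tau)=1+O(x^{-1/4})$ for $|\tau|\leq A_0n$, and so
$\Prob(X>0)\ll1/\log x$. The convergence of the sum of reciprocals follows by
partial summation.
\end{proof}

\end{document}
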